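# The growth of Betti and Bass numbers over local rings

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $M$ be a finitely generated module of infinite projective dimension over a commutative noetherian local ring $R$. We prove that its Betti numbers have exact order $n^{m-1}\rho^n$ for some real $\rho\ge1$ and integer $m\ge1$. In particular, they grow either polynomially or exponentially. The codepth of $R$ bounds both $m$ and the number of possible values of $\rho$. We also prove that the Bass numbers of every non-Gorenstein local ring grow exponentially. The same method gives the polynomial–exponential dichotomy for the loop space homology of a simply connected finite complex, over any field. Finally, we construct a module with Betti numbers $43,43,42,43,43,42,\dots$, so Betti sequences need not be eventually non-decreasing.

## 1. Introduction

Let $(R,\mathfrak m,k)$ be a commutative noetherian local ring, and let $c=\operatorname{edim}R-\operatorname{depth}R$ be its codepth. For a finitely generated module $M$ put
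$$\beta_n(M)=\dim_k\operatorname{Tor}^R_n(M,k),\qquad P_M(t)=\sum_n\beta_n(M)t^n,\qquad \mu^n(R)=\dim_k\operatorname{Ext}^n_R(k,R).$$
We write $u\asymp v$ when $u/v$ lies between two positive constants in the limit under consideration.

Avramov and Veliche [AV] showed that these numbers govern the size of stable cohomology. Over a Gorenstein ring, the ranks of $\widehat{\operatorname{Ext}}{}^n_R(k,k)$ are expressed by Betti numbers. Over any singular ring, the cokernel of $\operatorname{Ext}_R(k,k)\to\widehat{\operatorname{Ext}}_R(k,k)$ is a sum of shifts of one module, with the Bass numbers as multiplicities.

### The problems and what was known

Avramov's problems on infinite resolutions (see [Av2, §4]) include the following.

- Is subexponential growth of Betti numbers always polynomial?
- Is finite complexity bounded by the codepth?
- Are there lower bounds that match the upper bounds?
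- Does a given ring admit only finitely many exponential growth rates?
- Is every Betti sequence eventually non-decreasing?

Ramras [Ra] asked whether every Betti sequence is eventually constant or tends to infinity.

For $M=k$, the polynomial–exponential dichotomy is due to Gulliksen [Gu] and Avramov [Av1]. For other modules, answers were known under special hypotheses, such as finite complete intersection dimension [AGP], $\mathfrak m^3=0$ [Le], or $R$ generalized Golod [Su]. For arbitrary $R$ and $M$ one knew that growth is at most exponential, and Kimura [Ki] recently bounded the ratios $\beta_{n+1}/\beta_n$. Poincaré series can be irrational [An], so linear recurrences are not available.

Huneke, Jorgensen and Leuschke [JL], and Christensen, Striuli and Veliche [CSV] asked whether the Bass numbers of a non-Gorenstein ring grow exponentially. This was known for several classes, including Golod rings, fiber products, rings with $\mathfrak m^3=0$ [CSV], and graded Cohen–Macaulay domains [Ki]. The general question is recorded as open in [Ki].

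### Results

**Theorem A.** *Let $M$ be a finitely generated $R$-module of infinite projective dimension. There are a real number $\rho\ge1$ and an integer $m\ge1$ such that*
$$\beta_n(M)\asymp n^{m-1}\rho^n .$$
*Moreover, $(1-\rho t)^mP_M(t)$ has a finite nonzero limit as $t\uparrow1/\rho$.*

**Theorem B.** *There is a nonzero real polynomial $p_R(z)$ of degree at most $c$ that is divisible by $(z-\rho)^m$ for every pair $(\rho,m)$ occurring in Theorem A. In particular, at most $c$ values of $\rho$ occur, and Betti numbers of subexponential growth are $O(n^{c-1})$.*

The residue field of a singular complete intersection has $m=c$, so the degree bound is sharp.

**Theorem C.** *If $R$ is not Gorenstein, then $\mu^n(R)\asymp n^{m-1}\rho^n$ for some integer $m\ge1$ and some $\rho>1$.*

The method also applies in topology. Let $X$ be a simply connected finite complex. Félix, Halperin and Thomas proved that $H_*(\Omega X;\mathbb Q)$ grows polynomially or exponentially [FHT1]. Over $\mathbb F_p$ they obtained growth that is either polynomial or at least $C^{\sqrt n}$ with $C>1$ [FHT2]. To my knowledge, this was the best general bound.

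**Theorem D.** *Let $k$ be any field. Let $E\to X$ be a map of finite CW complexes, with $X$ simply connected and with homotopy fibre $Y$. Let $c$ be the top degree of $H^*(X;k)$. Then either $H_*(Y;k)$ is finite-dimensional, or*
$$\sum_{j=n}^{n+c}\dim_kH_j(Y;k)\asymp n^{m-1}\rho^n$$
*for some $\rho\ge1$ and some integer $1\le m\le c$. This applies in particular to $Y=\Omega X$.*

Our last result answers the monotonicity question and Ramras's question negatively. It also shows that Theorem A cannot be improved to $\beta_n\sim an^{m-1}\rho^n$.

**Theorem E.** *Over every field there is a finite-dimensional commutative local algebra with $\mathfrak m^4=0$ that has a module whose Betti sequence is $43,43,42$, repeated periodically.*

By [Le], there is no such example with $\mathfrak m^3=0$.

### Method

We attach a function $h_W$ on $(0,\infty)$ to each complex $W$ with finite length homology. If $K$ is the Koszul complex of $R$, then
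$$P_M(t)=h_{M\otimes K}(t)/h_K(t)$$
below the radius of convergence. Thus $h_K$ serves as a common denominator for all Poincaré series. We prove that the functions $h_W$ satisfy analogues of the interpolation formulas of Lagrange and Newton. These force $h_K$ to have finitely many zeros, each of integral order, with total order at most $c$.

The nilpotence argument in (F6) below is a form of the ghost lemma. Related uses of tensor products appear in [Ge] and [AIN].

## 2. The functions $h_W$

We work in the derived category of $R$, and $\otimes$ is the derived tensor product. Let $\mathcal P$ be the class of perfect complexes, and $\mathcal W$ the class of complexes whose total homology has finite length. For $W\in\mathcal W$ put
$$L_W(t)=\sum_n\operatorname{length}(H_nW)\,t^n,\qquad \|W\|=L_W(1).$$
The symbol $\preceq$ denotes coefficientwise inequality, and $f_{<a}$, $f_{\ge a}$ denote truncations of a series $f$. Let $K$ be the Koszul complex on a minimal generating set of $\mathfrak m$.

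We use the following facts. Here $\sigma=1$. We keep the letter because Section 6 uses the same arguments with $\sigma=-1$.

**(F1)** For $F,G\in\mathcal P$ and $W\in\mathcal W$ one has $P_{F\otimes G}=P_FP_G$ and $L_{F\otimes W}\preceq P_FL_W$. The suspension $\Sigma$ multiplies $P$ and $L$ by $t^\sigma$. A triangle $W'\to W\to W''$ gives $L_W\preceq L_{W'}+L_{W''}$.

**(F2)** For $F\in\mathcal P$ and $a\in\mathbb Z$ there is a triangle
$$F_{<a}\to F\to F_{\ge a}\xrightarrow{\ \delta\ }\Sigma F_{<a}$$
with $P_{F_{<a}}=(P_F)_{<a}$, $P_{F_{\ge a}}=(P_F)_{\ge a}$ and $H(\delta\otimes k)=0$.

**(F3)** For each $a$, every $W\in\mathcal W$ is the middle term of a triangle whose ends, in some order, are objects $U,V$ with $L_U=(L_W)_{\le a}$ and $L_V=(L_W)_{>a}$.

**(F4)** There are dualities $F\mapsto F^*$ on $\mathcal P$ and $W\mapsto W^\vee$ on $\mathcal W$ with $P_{F^*}(t)=P_F(1/t)$ and $L_{F^*\otimes W^\vee}(t)=L_{F\otimes W}(1/t)$.

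**(F5)** $L_K$ is supported in degrees $[0,c]$. If $P_F$ has no terms below degree $a$, then the coefficient of $t^a$ in $L_{F\otimes K}$ is $\beta_a(F)$.

**(F6)** If $f$ is a composite of $c+1$ maps $f_i$ in $\mathcal P$ with $H(f_i\otimes k)=0$, then $H(f\otimes K)=0$.

Facts (F1) and (F2) follow by using minimal free complexes and their brutal truncations. For (F3) use soft truncation. For (F4) use $\operatorname{Hom}(-,R)$ and Matlis duality. Fact (F5) follows from depth sensitivity and $H_0K=k$.

For (F6), filter $K$ by its soft truncations $K^{(q)}$, which carry the homology in degrees $\ge q$. The cone of $K^{(q+1)}\to K^{(q)}$ is a sum of shifts of $k$. So each $f_i$ sends a class coming from $H(-\otimes K^{(q)})$ to one coming from $H(-\otimes K^{(q+1)})$. Since $K^{(c+1)}=0$, the claim follows.

**Definition.** For $W\in\mathcal W$ and $t>0$, set
$$h_W(t)=\inf_{0\ne F\in\mathcal P}\frac{L_{F\otimes W}(t)}{P_F(t)} .$$

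**Lemma 2.1.**

1. *$0\le h_W\le L_W$, $\;h_{\Sigma W}=t^\sigma h_W$, and $h_{W^\vee}(t)=h_W(1/t)$.*
2. *$h_{G\otimes W}=P_Gh_W$ for $G\in\mathcal P$.*
3. *A triangle $W'\to W\to W''$ gives $h_W\le h_{W'}+h_{W''}$.*

*Proof.* Part (1) is immediate. For (2), assume $G\neq0$ and note that
$$h_WP_FP_G\le L_{F\otimes G\otimes W}\le P_GL_{F\otimes W}.$$
Divide by $P_F$ and take the infimum. For (3), given nonzero $F',F''\in\mathcal P$, put $F=F'\otimes F''$. Then
$$L_{F\otimes W}\le P_{F''}L_{F'\otimes W'}+P_{F'}L_{F''\otimes W''}.$$
Divide by $P_F$ and take both infima. ∎

We also apply (3) to rotated triangles. This costs a factor of at most $\max(t,1/t)$ on the shifted term.

## 3. Interpolation

For distinct positive numbers $t_1,\dots,t_r$, called *nodes*, put
$$\Lambda_W(t_1,\dots,t_r)=\sum_{i=1}^r\frac{h_W(t_i)}{\prod_{j\ne i}|t_i-t_j|}.$$
Throughout, $J\subset(0,\infty)$ is a compact interval.

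### The basic estimate

Fix nodes $t_1<\dots<t_r$, nonzero $F_1,\dots,F_r\in\mathcal P$, and $W\in\mathcal W$. Write $P_i=P_{F_i}$ and
$$\theta_i=L_{F_i\otimes W}(t_i)/P_i(t_i).$$
By the choice of $F_i$, we can make $\theta_i$ arbitrarily close to $h_W(t_i)$.

For $a\in\mathbb Z^r$ put $|a|=\sum a_i$ and
$$w(a)=\prod_i\frac{t_i^{a_i}}{P_i(t_i)},\qquad X(a)=\bigotimes_i(F_i)_{\ge a_i},\qquad Y(a)=\bigotimes_i\Sigma(F_i)_{<a_i}.$$
The tensor product $\delta(a)\colon X(a)\to Y(a)$ of the maps in (F2) defines a triangle
$$Z(a)\to X(a)\otimes W\to Y(a)\otimes W .$$
We write $[z^n]f$ for the coefficient of $z^n$ in $f$.

**Lemma 3.1.** *For every $s\in\mathbb Z$,*
$$\sum_{a\in\mathbb Z^r}w(a)\,[z^{|a|+s}]L_{Z(a)}(z)\ \le\ \sum_{i=1}^r t_i^{\sigma(i-1)-s}\,\theta_i\prod_{j\ne i}\frac{t_j}{|t_j-t_i|}.$$

*Proof.* Factor $\delta(a)$ into $r$ maps, the $i$th of which applies $\delta$ in position $i$. The fibre of that map has $F_i$ in position $i$. The octahedral axiom and (F1) give
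$$L_{Z(a)}(z)\preceq\sum_i z^{\sigma(i-1)}L_{F_i\otimes W}(z)\prod_{j<i}(P_j)_{<a_j}(z)\prod_{j>i}(P_j)_{\ge a_j}(z).$$
Call the $i$th summand $E_i(z)$. It does not depend on $a_i$, so
$$\sum_{a_i}t_i^{a_i}[z^{|a|+s}]E_i(z)=t_i^{-s-\sum_{j\ne i}a_j}E_i(t_i).$$
The sums over the remaining $a_j$ are geometric:
$$\sum_{a_j}(t_j/t_i)^{a_j}(P_j)_{\ge a_j}(t_i)=P_j(t_j)\frac{t_j}{t_j-t_i}\qquad(t_j>t_i),\tag{3.1}$$
$$\sum_{a_j}(t_j/t_i)^{a_j}(P_j)_{<a_j}(t_i)=P_j(t_j)\frac{t_j}{t_i-t_j}\qquad(t_j<t_i).$$
All terms are non-negative, so the rearrangements are valid. Divide by $\prod_j P_j(t_j)$. ∎

**Proposition 3.2.** *The function $\Lambda_K(t_1,\dots,t_{c+1})$ has a positive lower bound for nodes in $J$.*

*Proof.* Take $W=K$ and $r=c+1$. By (F6), $\delta(a)\otimes K$ is zero on homology. Hence $L_{X(a)\otimes K}\preceq L_{Z(a)}$. By (F5),
$$[z^{|a|}]L_{Z(a)}\ge\prod_i\beta_{a_i}(F_i).$$
Since $\sum_aw(a)\prod_i\beta_{a_i}(F_i)=1$, the left side of Lemma 3.1 with $s=0$ is at least $1$. Now let $\theta_i\to h_K(t_i)$. ∎

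**Proposition 3.3.** *Given $J$, $q\ge0$ and $r\ge1$, there is a constant $C$ with the following properties. Let $L_W$ be supported in degrees $[-q,q]$, let $t_1<\dots<t_r$ lie in $J$, and put $\Lambda=\Lambda_W(t_1,\dots,t_r)$.*

1. *The function $h_W$ is $C\|W\|$-Lipschitz on $J$.*
2. *There is a $C\|W\|$-Lipschitz function $g\colon J\to[0,C\|W\|]$ such that, for $t\in J$ with $t<t_1$,*
$$\left|\frac{h_W(t)}{\prod_i(t_i-t)}-g(t)\right|\le\frac{C\Lambda}{t_1-t}.$$
3. *For $t\in J\setminus[t_1,t_r]$,*
$$h_W(t)\le C\left(\|W\|+\frac{\Lambda}{\min_i|t-t_i|}\right)\prod_i|t-t_i| .$$

*Proof.* Constants in this proof depend only on $J,q,r$. Use (F3) to cut $X(a)\otimes W$ into a part $U(a)$ in degrees $\le|a|+q$ and a part $V(a)$ in higher degrees.

The object $U(a)$ lies in degrees $[|a|-q,|a|+q]$. By (F1),
$$\|U(a)\|\le\|W\|\prod_i\sum_{j=0}^{2q}\beta_{a_i+j}(F_i).$$
Therefore
$$\sum_aw(a)\|U(a)\|\le\|W\|\prod_i\sum_{j=0}^{2q}t_i^{-j}\le C\|W\|.\tag{3.2}$$
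In particular, the function
$$G(t)=\sum_aw(a)\,t^{-|a|}h_{U(a)}(t)$$
is at most $C\|W\|$ on $J$.

The object $Y(a)\otimes W$ lies in degrees $\le|a|+q$, so $L_{V(a)}\preceq(L_{Z(a)})_{>|a|+q}$. Let $t<t_1$. Multiplying Lemma 3.1 by $t^s$ and summing over $s>q$ gives
$$E(t):=\sum_aw(a)\,t^{-|a|}L_{V(a)}(t)\le\sum_i\frac{t_i}{t_i-t}\,t_i^{\sigma(i-1)}\theta_i\prod_{j\ne i}\frac{t_j}{|t_j-t_i|}.\tag{3.3}$$
Lemma 2.1(2) and the calculation (3.1) give
$$\sum_aw(a)\,t^{-|a|}h_{X(a)\otimes W}(t)=h_W(t)\prod_i\frac{t_i}{t_i-t}.$$
By Lemma 2.1(3), we conclude that
$$-C\,E(t)\ \le\ h_W(t)\prod_i\frac{t_i}{t_i-t}-G(t)\ \le\ E(t).\tag{3.4}$$

To prove (1), take $r=1$, multiply the right inequality by $(t_1-t)/t_1$, and let $\theta_1\to h_W(t_1)$. This gives
$$h_W(t)-h_W(t_1)\le C\|W\|(t_1-t).$$
The same inequality for $W^\vee$, at the points $1/t_1<1/t$, bounds the opposite difference.

To prove (2), apply (1) to the shifts of the $U(a)$ that lie in degrees $[-q,q]$. By (3.2), $G$ is $C\|W\|$-Lipschitz, uniformly in the $F_i$. Let $\theta_i\to h_W(t_i)$. By the Arzelà–Ascoli theorem, a subsequence of the functions $G/\prod t_i$ converges to some $g$. Now (2) follows from (3.3) and (3.4).

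Part (3) follows from (2) when $t<t_1$. When $t>t_r$, apply (2) to $W^\vee$ and the reciprocal nodes. ∎

### Zeros

Define the order of $h_W$ at $\tau>0$ by
$$d_W(\tau)=\sup\{r\in\mathbb Z_{\ge0}: h_W(t)=O(|t-\tau|^r)\text{ as }t\to\tau\}.$$

**Theorem 3.4.** *Let $\tau$ be an interior point of $J$, and let $L_W$ be supported in $[-q,q]$.*

1. *Let $r\ge0$ be an integer. If $h_W(t)=O((\tau-t)^r)$ as $t\uparrow\tau$, then $h_W(t)\le C\|W\|\,|t-\tau|^r$ on $J$, with $C$ depending only on $J,q,r$.*
2. *If $d=d_W(\tau)$ is finite, then $h_W(t)\asymp|t-\tau|^d$ on both sides of $\tau$. Moreover, $h_W(t)/(\tau-t)^d$ has a positive limit as $t\uparrow\tau$.*
3. *$\sum_{\tau>0}d_K(\tau)\le c$.*

*Proof.* (1) The case $r=0$ follows from $h_W\le L_W$. Otherwise use the nodes $\tau-i\varepsilon$ for $1\le i\le r$. They have $\Lambda=O(\varepsilon)$. Let $\varepsilon\to0$ in Proposition 3.3(3), and use continuity at $t=\tau$.

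(2) We first show that the left limit exists. For $d=0$ this is continuity. For $d\ge1$, the nodes $\tau+i\varepsilon$ with $1\le i\le d$ have $\Lambda=O(\varepsilon)$. By Proposition 3.3(2), the function $h_W(t)/(\tau-t)^d$ is, for $t<\tau$, a pointwise limit of uniformly Lipschitz functions. So it is Lipschitz and has a limit at $\tau$.

For the lower bound, suppose that $h_W(s)/|s-\tau|^d\to0$ along a sequence $s\to\tau$ with $s\ne\tau$. Adjoin $s$ to the $d$ nodes $\tau+i\varepsilon$. As $\varepsilon\to0$, the resulting $\Lambda$ tends to $h_W(s)/|s-\tau|^d$. Fix $t\ne\tau$ in Proposition 3.3(3). Let $\varepsilon\to0$, and then let $s\to\tau$ along the sequence. We obtain $h_W(t)\le C\|W\|\,|t-\tau|^{d+1}$, contradicting the definition of $d$.

(3) Suppose not. Choose distinct $\tau_j$ and integers $1\le e_j\le d_K(\tau_j)$ with $\sum e_j=c+1$. The nodes $\tau_j+i\varepsilon$ with $1\le i\le e_j$ have $\Lambda_K=O(\varepsilon)$. This contradicts Proposition 3.2. ∎

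## 4. Proofs of Theorems A and B

Let $M$ be a minimal free resolution of a complex with finitely generated total homology. Assume that infinitely many $\beta_n=\beta_n(M)$ are nonzero. Then $M\otimes K\in\mathcal W$. Put $W_n=M_{\ge n}\otimes K$. There is a triangle
$$M_{<n}\otimes K\to M\otimes K\to W_n,\tag{4.1}$$
so $W_n\in\mathcal W$.

In any given degree, the homology of $W_n$ can be computed from a finite truncation of $M_{\ge n}$. By (F1) and (F5), we have $L_{W_n}\preceq(P_M)_{\ge n}L_K$, and the coefficient of $t^n$ in $L_{W_n}$ is $\beta_n$. From now on $n$ is large. Then (4.1) shows that $L_{W_n}$ is supported in $[n,n+c]$. Hence
$$\beta_n\le\|W_n\|\le\|K\|(\beta_n+\dots+\beta_{n+c}).$$
Also $\|W_{n+1}\|\le\|W_n\|+\beta_n\|K\|\le(1+\|K\|)\|W_n\|$. So the radius of convergence $\tau$ of $P_M$ lies in $(0,1]$.

Set
$$\rho=1/\tau,\qquad d=d_K(\tau),\qquad y_n=\beta_n\tau^n,\qquad x_n=\|W_n\|\tau^n .$$
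For some constant $C_1$ we have
$$y_n\le x_n\le C_1(y_n+\dots+y_{n+c}).\tag{4.2}$$

Put $f_n(t)=(\tau/t)^nh_{W_n}(t)$. This is $\tau^n$ times the function $h$ of a shift of $W_n$ lying in degrees $[0,c]$. Fix $J$ with $\tau$ in its interior. Proposition 3.3(3) and Theorem 3.4(1) then apply to $f_n$, with $x_n$ in place of $\|W\|$ and with constants independent of $n$.

**Step 1: the singularity of $P_M$.** For $t<\tau$ we have $L_{W_n}(t)\to0$. Lemma 2.1 and (4.1) give
$$h_{M\otimes K}(t)=P_M(t)\,h_K(t)\qquad(0<t<\tau).\tag{4.3}$$
The same argument for $M_{\ge n}$ gives
$$f_n(\tau e^{-\varepsilon})=h_K(\tau e^{-\varepsilon})\sum_{j\ge0}y_{n+j}e^{-\varepsilon j}\qquad(\varepsilon>0).\tag{4.4}$$
By (4.3) and Theorem 3.4, $d_{M\otimes K}(\tau)\le d\le c$. Put $m=d-d_{M\otimes K}(\tau)$. Theorem 3.4(2) gives a constant $A>0$ with
$$P_M(t)\sim A(1-t/\tau)^{-m}\qquad(t\uparrow\tau).\tag{4.5}$$

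**Step 2: $m\ge1$.** Suppose $m=0$. Then $\sum y_j$ converges, so $f_n(t)=O((\tau-t)^d)$ as $t\uparrow\tau$. Theorem 3.4(1) gives $f_n(t)\le Cx_n(\tau-t)^d$, uniformly in $n$. Divide (4.4) by $h_K$ and let $\varepsilon\to0$. With (4.2), this yields
$$\sum_{j\ge n}y_j\le C'(y_n+\dots+y_{n+c}).$$
So the tails of $\sum y_j$ decay exponentially. This is impossible, since $\tau$ is the radius of convergence. Thus $1\le m\le d$.

**Step 3: the lower bound for $x_n$.** By (4.5) and Karamata's Tauberian theorem, $\sum_{j\le N}y_j\sim AN^m/m!$. For fixed $\lambda>0$, summation by parts gives
$$n^{-m}\sum_{j\ge0}y_{n+j}e^{-\lambda j/n}\longrightarrow\frac{A}{(m-1)!}\int_0^\infty(1+v)^{m-1}e^{-\lambda v}\,dv=A\lambda^{-m}\sum_{i<m}\frac{\lambda^i}{i!}.$$
Write $h_K(\tau e^{-\varepsilon})\sim B\varepsilon^d$ with $B>0$. By (4.4),
$$n^{d-m}f_n(\tau e^{-\lambda/n})\longrightarrow\varphi(\lambda):=AB\,\lambda^{d-m}\sum_{i<m}\frac{\lambda^i}{i!}.\tag{4.6}$$
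The polynomial $\varphi$ has degree exactly $d-1$.

If $d=1$, then $m=1$, and (4.6) together with $f_n\le Cx_n$ gives $\liminf x_n>0$.

If $d\ge2$, apply Proposition 3.3(3) to $f_n$ with the $d-1$ nodes $\tau e^{-i/n}$, $1\le i\le d-1$. By (4.6), $\Lambda=O(n^{m-2})$. For fixed $\lambda\ge2d$ and large $n$ we get
$$f_n(\tau e^{-\lambda/n})\le C(\lambda/n)^{d-1}\bigl(x_n+n^{m-1}/\lambda\bigr),$$
with $C$ independent of $\lambda$. Hence
$$\frac{\varphi(\lambda)}{\lambda^{d-1}}\le C\Bigl(\liminf_n\frac{x_n}{n^{m-1}}+\frac1\lambda\Bigr).$$
Letting $\lambda\to\infty$ gives $\liminf x_n/n^{m-1}>0$.

**Step 4: the upper bound for $x_n$.** Now use the $d$ nodes $\tau e^{-i/n}$, $1\le i\le d$. By (4.6), $\Lambda=O(n^{m-1})$. Fix a large integer $N$ and put $\varepsilon=1/N$. As $n\to\infty$, Proposition 3.3(3) gives
$$f_n(\tau e^{\pm\varepsilon})\le C\varepsilon^dx_n+O_N(n^{m-1}),\tag{4.7}$$
with $C$ independent of $N$. Lemma 2.1, applied to (4.1) at $t=\tau e^{\varepsilon}$, gives
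$$h_K(\tau e^\varepsilon)\sum_{j\ge1}y_{n-j}e^{-\varepsilon j}\le Cf_n(\tau e^\varepsilon)+O(1).\tag{4.8}$$
We have $h_K(\tau e^{\pm\varepsilon})\asymp\varepsilon^d$. Combining (4.4), (4.7) and (4.8) therefore gives
$$\sum_{|j|\le N}y_{n+j}\le C_2x_n+O_N(n^{m-1}),\tag{4.9}$$
with $C_2$ independent of $N$.

For $0\le i\le N-c$, use (4.2) at $n$ and (4.9) at $n+i$ to get
$$x_n\le C_1C_2x_{n+i}+O_N(n^{m-1}).$$
Sum over $i$, and apply (4.2) and (4.9) once more:
$$(N-c+1)x_n\le(c+1)C_1^2C_2^2\,x_n+O_N(n^{m-1}).$$
For $N$ large enough, this gives $x_n=O(n^{m-1})$.

Steps 3 and 4, with (4.2), prove
$$\beta_n+\dots+\beta_{n+c}\asymp n^{m-1}\rho^n.\tag{4.10}$$

**Step 5: individual Betti numbers.** In high degrees, $M$ is the minimal resolution of a module. So $\beta_{n+1}\le C\beta_n$ for large $n$, by [Ki, Theorem 1.1].

This bound also follows from the uniform Artin–Rees theorem for syzygies [AHS]. That theorem gives an integer $s$ such that $\Omega=\operatorname{Im}(M_{n+1}\to M_n)$ satisfies $\Omega\cap\mathfrak m^sM_n\subseteq\mathfrak m\Omega$ for all large $n$. Hence $\beta_{n+1}\le\operatorname{length}(R/\mathfrak m^s)\,\beta_n$.

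Now (4.10) gives $\beta_n\asymp n^{m-1}\rho^n$. With (4.5), this proves Theorem A.

For Theorem B, take
$$p_R(z)=\prod_{\tau>0}(z-1/\tau)^{d_K(\tau)}.$$
Its degree is at most $c$ by Theorem 3.4(3), and $m\le d_K(1/\rho)$ by Step 1. ∎

## 5. Bass numbers and stable cohomology

*Proof of Theorem C.* Completion preserves Bass numbers, so we may assume that $R$ has a dualizing complex $D$. Normalize it so that $\mathbf R\!\operatorname{Hom}(k,D)\simeq k$. Then $\beta_n(D)=\mu^n(R)$. Since $R$ is not Gorenstein, infinitely many of these numbers are nonzero. Section 4 gives $\mu^n(R)\asymp n^{m-1}\rho^n$. It remains to exclude $\rho=1$.

Put $e=\operatorname{edim}R$. The self-duality of $K$ and local duality give
$$D\otimes K\simeq\Sigma^e\,\mathbf R\!\operatorname{Hom}(K,D)\simeq\Sigma^eK^\vee.$$
So (4.3) reads
$$h_K(t)\sum_n\mu^n(R)t^n=t^e\,h_K(1/t)\qquad(0<t<1/\rho).$$
By Theorem 3.4(2), $h_K$ has the same order on both sides of $1$. Thus $h_K(1/t)/h_K(t)$ stays bounded as $t\uparrow1$. If $\rho=1$, this forces $\sum_n\mu^n(R)<\infty$, a contradiction. ∎

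In particular, the multiplicities in the Avramov–Veliche decomposition recalled in the introduction grow exponentially whenever $R$ is not Gorenstein. For Gorenstein rings we obtain the following.

**Corollary 5.1.** *Let $R$ be Gorenstein and let $M$ be a finitely generated module of infinite projective dimension. There are real numbers $\rho_\pm\ge1$ and integers $1\le m_\pm\le c$ with*
$$\dim_k\widehat{\operatorname{Ext}}{}^{\,\pm n}_R(M,k)\asymp n^{m_\pm-1}\rho_\pm^{\,n}\qquad(n\to\infty).$$

*Proof.* Stable cohomology is computed by a complete resolution [AV, §2]. Let $N$ be a maximal Cohen–Macaulay syzygy of $M$. Up to a shift, a complete resolution is obtained by splicing the minimal resolution of $N$ with the dual of that of $\operatorname{Hom}(N,R)$. Both modules have infinite projective dimension, so Theorems A and B apply. ∎

## 6. Proof of Theorem D

The cochains $\mathcal A=C^*(X;k)$ form an $E_\infty$-algebra, augmented by a base point. Its derived category of modules is therefore tensor triangulated, and $-\otimes_{\mathcal A}k$ is symmetric monoidal [KM].

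Let $\mathcal P$ be the perfect modules and $\mathcal W$ the modules with finite-dimensional cohomology. Put $K=\mathcal A$, $\sigma=-1$, and
$$P_F(t)=\sum_n\dim H^n(F\otimes_{\mathcal A}k)\,t^n,\qquad L_W(t)=\sum_n\dim H^n(W)\,t^n .$$

Since $X$ is simply connected, the underlying associative DG algebra has a non-negatively graded model with $\mathcal A^0=k$ and $\mathcal A^1=0$. A module whose cohomology is bounded below and of finite type has a minimal semifree resolution $\mathcal A\otimes_kV$. Here $V$ is bounded below and of finite type, and $dV^n\subseteq\mathcal A^{\ge2}\otimes V^{<n}$; see [FHT3]. We check the six facts.

- The submodules $\mathcal A\otimes V^{<a}$ give (F2). The resulting filtration and the Künneth formula give (F1).
- If $V^{<a}=0$, then $H^a(\mathcal A\otimes V)=V^a$. This gives (F5).
- For (F3), take the submodule consisting of $W^{>a}$ and a complement to the cocycles in $W^a$.
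- For (F4), use $\mathbf R\!\operatorname{Hom}_{\mathcal A}(-,\mathcal A)$ and $\operatorname{Hom}_k(-,k)$.
- A module with cohomology only in degree $q$ is a sum of shifts of $k$: project its minimal resolution onto $V^q$. So (F3) filters $K$ in $c+1$ steps by sums of shifts of $k$, and the proof of (F6) applies.

Take $M=C^*(E;k)$, so that $M\otimes K=M\in\mathcal W$. The Eilenberg–Moore theorem gives $H^*(M\otimes_{\mathcal A}k)\cong H^*(Y;k)$. The minimal resolution of $M$ supplies the truncations used in Section 4. The proofs of (4.10) and of $1\le m\le c$ used only these truncations and (F1)–(F6). They therefore prove Theorem D. ∎

## 7. Proof of Theorem E

This section is independent of the previous ones, and tensor products are now ordinary ones. We build a periodic complex whose homology lies at the top and in the socle of its coefficient module. We then change the module structure so that these two parts cancel.

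Let $Q=k[u_1,\dots,u_7]$ and $\mathfrak n=(u_1,\dots,u_7)$. Let $G$ be the direct sum of the shifts of the Koszul complex of $Q$ by all multiples of $3$. We record $3$-periodic sequences as elements of $\mathbb Z[t]/(t^3-1)$. The ranks $b_n$ of $G$ are then given by
$$b=(1+t)^7=43+43t+42t^2.$$

Suppose a periodic complex with ranks $b$ and linear entries is tensored with a finite-dimensional graded module $N$. Let $\eta_j$ record the dimensions of the homology with coefficients in $N_j$. Taking Euler characteristics of the linear strands gives
$$\sum_j(-t)^j\eta_j=b\sum_j(-t)^j\dim N_j.\tag{7.1}$$

### Step 1: a generic complex

For $n\in\mathbb Z/3$, let $D_n$ be a $b_{n-1}\times b_n$ matrix of indeterminates. Let $\widetilde S$ be the polynomial ring on all their entries, modulo the entries of the products $D_nD_{n+1}$. The $D_n$ define a periodic complex $F$ over $\widetilde S$. There is a graded surjection $\pi\colon\widetilde S\to Q$ with $F\otimes Q=G$.

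*The complex $F$ has no homology with coefficients of degree $0$ or $1$.* Degree $0$ is clear. In degree $1$, the $\mathbb Z^3$-grading of $\widetilde S$ reduces us to a cycle $v$ whose entries are linear in the entries of a single $D_p$. Write $D_n=(x_{ij})$, so that $\sum_jx_{ij}v_j=0$ for all $i$.

- If $p=n$, no relations of $\widetilde S$ are involved. Each $v_j$ lies in the span of every row of $D_n$, so $v=0$.
- If $p=n-1$, then $\sum_jx_{1j}v_j$ is a linear combination of entries of $D_{n-1}D_n$. Comparing the coefficients of the $x_{2j}$ shows that the combination is trivial. So $v=0$.
- If $p=n+1$, then $\sum_jx_{1j}v_j$ is a linear combination of entries of $D_nD_{n+1}$. Comparing the coefficients of the $x_{1j}$ shows that $v$ is a combination of columns of $D_{n+1}$.

Put
$$S=\widetilde S/\bigl((\ker\pi)_3+\widetilde S_{\ge4}\bigr),\qquad I=(\ker\pi)_2\oplus S_3 .$$
Then $S_3=Q_3$. The ideal $I$ lies in the socle of $S$ and maps to zero in $Q/\mathfrak n^3$.

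*Every homology class of $F\otimes S$ has a representative in $F\otimes I$.* Only degree $2$ needs proof. A cycle of degree $2$ maps to a cycle in $G$, which is a boundary. Subtracting a lift of that boundary moves the cycle into $F\otimes I$.

Let $\eta_2,\eta_3$ record the homology of $F\otimes S$, and put $\gamma=\eta_2+\eta_3$.

### Step 2: balancing dimensions

Call a finite-dimensional graded $Q$-module $N=N_0\oplus N_1\oplus N_2$ *admissible* if $G\otimes N$ has $\eta_1(N)=0$. Put
$$\Delta(N)=\eta_0(N)-t\,\eta_2(N).$$
This is additive on direct sums.

**Lemma 7.1.** *There is an admissible $N$ with $\Delta(N)=t\gamma$.*

*Proof.* The module $k$ has $\Delta=b$ when placed in degree $0$, and $\Delta=-tb$ when placed in degree $2$.

Over any field, every increasing sequence $d_0<\dots<d_7$ is the degree sequence of a pure resolution of a finite length $Q$-module [ES]. Let $V$ be such a module for $(0,1,2,3,6,7,8,9)$. It is generated in degree $0$ and has socle in degree $2$. Its $i$th Koszul homology has coefficients in $V_{d_i-i}$, so $V$ is admissible.

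By the Herzog–Kühl equations, the Betti numbers of $V$ are proportional to $\prod_{j\ne i}|d_i-d_j|^{-1}$. So they equal $\nu\cdot(5,27,54,42,42,54,27,5)$ for an integer $\nu>0$. Thus
$$\Delta(V)=\nu(5+27t+54t^2+42t^3-42t^5-54t^6-27t^7-5t^8)=-7\nu(1-t^2).$$
Since $1-t^2=b-tb$, the values of $\Delta$ on sums of these three modules fill the group $\Gamma=\mathbb Zb+\mathbb Ztb$.

The group $\Gamma$ is the kernel of
$$\lambda(a_0+a_1t+a_2t^2)=43(a_0+a_2)-85a_1 ,$$
and $\lambda(t^2b)=128$. It therefore suffices to find an admissible $N$ with $\lambda\Delta(N)=\lambda(t\gamma)$. The congruences below are modulo $\Gamma$.

The complex $G\otimes Q/\mathfrak n^4$ has the same $\eta_3$ as $F\otimes S$, and its only other homology is $\eta_0=1$. Applying (7.1) to both complexes gives
$$1-\eta_3=(1-7t+28t^2-84)\,b,\qquad t^2\eta_2-\eta_3=(1-s_1t+s_2t^2-84)\,b,$$
where $s_j=\dim S_j$. Hence $t\eta_3\equiv t+7t^2b$ and $t\eta_2\equiv t^2$. So $\lambda(t\gamma)=854$.

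Let $N'$ be the $k$-dual of $Q/\mathfrak n^3$, placed in degrees $0,1,2$. By the self-duality of the Koszul complex, it is admissible with $\eta_2(N')=t^7$. Formula (7.1) gives
$$\Delta(N')\equiv t^2b-1-t^2,\qquad\lambda\Delta(N')=42.$$
The module $N''=Q/(\mathfrak n^3,u_5,u_6,u_7)$ is admissible with $\eta_0(N'')=(1+t)^3$. Formula (7.1) gives
$$\Delta(N'')\equiv(1+t^2)(1+t)^3-t^2b,\qquad\lambda\Delta(N'')=-208.$$
Finally, $55\cdot42-7\cdot208=854$. ∎

### Step 3: cancellation

Take $N$ as in the lemma and view it as an $S$-module. Put $T=S\oplus N$ and $B=I\oplus N_2$. Let $\partial$ be the differential of $F\otimes T$. Then
$$H_n(F\otimes T)=Z_n\oplus C_n,$$
where $Z_n$ is the space of cycles with coefficients in $N_0$, and $C_n$ is the image of $F_n\otimes B$ in homology. The lemma says that $\dim Z_n=\dim C_{n-1}$.

For $n\in\mathbb Z/3$, choose a linear map $\psi_n\colon N_0^{b_n}\to B^{b_{n-1}}$ that induces an isomorphism $Z_n\to C_{n-1}$. It is a matrix of the same size as $D_n$. So each indeterminate $x$ corresponds to a linear map $\phi_x\colon N_0\to B$. Extend $\phi_x$ by zero on $S\oplus N_1\oplus N_2$.

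Let $x$ act on $T$ by $x+\phi_x$. For all indeterminates $x,x'$ we have
$$x\phi_{x'}=\phi_{x'}x=\phi_x\phi_{x'}=0.$$
So products of two or more of the operators are unchanged. The relations of $S$ have degree at least $2$, so we obtain a new $S$-module structure $*$ on $T$. For this structure, the differential of $F\otimes T$ is $\partial+\psi$.

*The new complex is exact.* Let $v$ be a cycle, with $N_0$-component $v_0$. The $N_1$-component of $(\partial+\psi)v$ is $\partial v_0$, so $v_0\in Z_n$. Since $\psi v_0=-\partial v$ is a $\partial$-boundary, $v_0=0$. Thus $v$ is a $\partial$-cycle with class in $C_n$, and
$$v=\psi z+\partial w\quad\text{for some }z\in Z_{n+1}\text{ and some }w.$$
Likewise $\psi w=\psi z'+\partial w'$ with $z'\in Z_{n+1}$. Here $\partial w'$ has no $N_1$-component, so we may delete the $N_0$-component of $w'$. Then $\psi w'=0$, and
$$v=(\partial+\psi)(z+w-z'-w').$$

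### Step 4: the ring

Define a commutative product on $R=S\oplus N$ by
$$(s+y)(s'+y')=ss'+s*y'+s'*y\qquad(s,s'\in S,\ y,y'\in N).$$
Associativity with at most one factor from $N$ is the module axiom. Every triple product with at least two factors from $N$ vanishes, because $S*N\subseteq I\oplus N$ and $I*N=0$.

Thus $R$ is a finite-dimensional local $S$-algebra with maximal ideal $\mathfrak m=S_{\ge1}\oplus N$. Since $S_{\ge4}=0$ and $S_3*N=0$, we have $\mathfrak m^4=0$.

By Step 3, $F\otimes R$ is an exact complex of free $R$-modules, and its matrices have entries in $\mathfrak m$. Its non-negative part is therefore the minimal resolution of $\operatorname{Coker}(D_1\otimes R)$. This module has Betti numbers $43,43,42,43,43,42,\dots$ ∎
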